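\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title{The Mackey analogy for actions of $q$-deformed compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
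\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\bx}{\mathbin{\square}}

\begin{document}

\begin{abstract}
Let $U$ be a simply connected compact semisimple Lie group and $U_q$ its $q$-deformation. We prove that every action of $U_q$ on a separable C*-algebra has a classical limit. This is an action of $U$, canonical up to equivariant KK-equivalence, whose underlying algebra and crossed product are KK-equivalent to the given ones. Conversely, a single C*-algebra provides a functorial quantization of all actions of $U$. These constructions make the Kasparov category of $U$ a direct factor of that of $U_q$. We deduce that quantum symmetric spaces are KK-equivalent to their classical counterparts, and we obtain a split injective Connes-Kasparov map with arbitrary coefficients for every $q$-deformed real form.
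\end{abstract}

\maketitle

Let $G$ be a real semisimple Lie group with maximal compact subgroup $K$. Very little is lost when $G$ is contracted onto its motion group $K\ltimes(\mathfrak g/\mathfrak k)$: the tempered duals of the two groups are in natural bijection, and their reduced C*-algebras have the same K-theory. This is the Mackey analogy, developed by Higson \cite{Hi} and Afgoustidis \cite{Af1,Af2}. Its K-theoretic half is tied to a statement about all actions at once. By the work of Kasparov \cite{Ka}, as recast by Meyer and Nest \cite{MN1}, the equivariant Kasparov category $\KK^G$ is a product of two categories, one of which is equivalent to $\KK^K$. The Connes-Kasparov map with coefficients is the inclusion of the corresponding summand.

A parallel theory has begun to emerge for quantum groups. Suppose that $G$ is a real form of a simply connected complex group with compact form $U$. The reduced C*-algebra $C^*_{q,r}(G)$ of De Commer's quantization \cite{DC,DCDT} is built from one action of $U_q$, the quantum symmetric space $C(K_q\backslash U_q)$, by taking its crossed product by the coideal $K_q$. At $q=1$ the same recipe gives the C*-algebra $C(K\backslash U)\rtimes K$ of a transformation groupoid $G_0^\star$. Monk and Voigt \cite{MV} proved that this contraction preserves K-theory for complex $G$, see also \cite{Vo2}, and Gaudillot-Estrada \cite{GE} established the full Mackey analogy for $\mathrm{SL}(2,\mathbb R)$. In the same spirit, Nagy \cite{Na}, Neshveyev and Tuset \cite{NT1} and Yamashita \cite{Ya} compared $U_q$, and its quotients by Poisson-Lie subgroups, with their classical versions. Each of these results concerns an action for which a continuous field is available beforehand. A general action of $U_q$ comes with no such field. Nor can a general action of $U$ be deformed by the Drinfeld twist, because this twist is not a cocycle.

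We show here that the analogy nevertheless holds for all actions, in every rank. We construct an exact functor $\Cl:\KK^{U_q}\to\KK^U$, the classical limit, together with natural KK-equivalences
$$\Cl(B)\simeq B,\qquad \Cl(B)\rtimes U\simeq B\rtimes U_q,$$
the first of which is equivariant for the maximal torus. We prove that $\Cl$ is the projection onto a direct factor:
$$\KK^{U_q}\;\simeq\;\KK^U\times\cN_q,$$
where $\cN_q$ consists of the actions whose crossed product is KK-contractible (Theorem \ref{main}). The inclusion of the first factor comes from a functor on C*-algebras. Namely, there is one C*-algebra $\cQ$, with commuting actions of $U$ and $U_q$, such that $A\mapsto(A\otimes\cQ)\rtimes U$ quantizes every action of $U$ (Theorem \ref{quant}).

The functor $\Cl$ agrees with the limit of any nuclear continuous field of actions whose crossed product is constant in KK-theory (Theorem \ref{fields}). It follows that $C(K_q\backslash U_q)$ is KK-equivalent to $C(K\backslash U)$ for every real form. We also obtain, for every real form and every $U_q$-algebra $B$, a split monomorphism
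$$\Cl(B)\rtimes K\longrightarrow B\rtimes K_q,$$
which is invertible when $B$ is a quantized action (Theorem \ref{CK}). For $\mathrm{SL}(2,\mathbb R)$ it is invertible for all $B$, which extends the K-theoretic result of \cite{GE} to arbitrary coefficients.

Our method is to recover an action, quantum or classical, from its restriction to the maximal torus and a descent datum, and then to observe that descent data do not depend on $q$. For $q=1$ the passage to the torus goes back to Atiyah and McLeod \cite{McL}, see also \cite{HLS,MN2}; the categorical form of descent is taken from Balmer \cite{Ba}. The analytic input is an equivariant KK-equivalence between the quantum flag manifold and a finite set. This equivalence is due to Voigt \cite{Vo1} for $\mathrm{SU}(2)$ and to Voigt and Yuncken \cite{VY} for $\mathrm{SU}(3)$. We derive it from Berezin-Toeplitz quantization, using asymptotics of Clebsch-Gordan coefficients of the kind studied in \cite{VV,BGN}.

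The first section collects the tools from Kasparov theory and category theory. The second section treats the quantum flag manifold. In the third section we construct the classical limit and the quantization functor. The last section contains the applications to continuous fields and to real forms.

Throughout, $U$ is a simply connected compact semisimple Lie group, $T$ is a maximal torus, and $q\neq1$ is a positive number. All C*-algebras are separable, multiplier algebras excepted, and tensor products are minimal. Kasparov products are written as compositions.

\section{Preliminaries on equivariant Kasparov theory}

In this section $t$ is any positive number, possibly equal to $1$.

\subsection{The quantum group and its actions}
Let $P$ be the weight lattice, $P^+$ the set of dominant weights, $\rho$ the half-sum of the positive roots, and $W$ the Weyl group. Put $N=|W|$. By \cite{St}, the ring $R(T)=\Z[P]$ has a basis over $R(U)=R(T)^W$ consisting of characters $e^{\nu_1},\dots,e^{\nu_N}$. We fix one with $\nu_1=0$. If $\mathrm{ch}:R(T)\to R(U)$ is the map given by Weyl's character formula, the $R(U)$-bilinear form $(f,g)\mapsto\mathrm{ch}(fg)$ is unimodular \cite[Proposition 1.6]{KL}.

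The compact quantum group $U_t$ is defined by the quantized enveloping $*$-algebra with $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$ and $E_i^*=F_iK_i$, see \cite{NT2}. We have $U_1=U$. The quantum group $U_t$ is coamenable, it contains $T$, and it is isomorphic to $U_{1/t}$ by an isomorphism preserving $T$. We denote by $V_\lambda$ its irreducible representation of highest weight $\lambda$, by $\eta_\lambda$ a unit highest weight vector, and by $d(\lambda)$ the quantum dimension. The weight spaces of a representation $V$ are written $V[\nu]$.

The matrix coefficients $c_{w,v}=\langle w,\cdot\,v\rangle$ span a dense $*$-subalgebra $\mathcal O(U_t)$ of $C(U_t)$, and $c_{w,v}c_{w',v'}=c_{w\otimes w',v\otimes v'}$. There is a character $\mu\mapsto Q_\mu>0$ of $P$ such that, in $L^2(U_t)$,
\begin{equation}\label{schur}
\|c_{w,v}\|_2^2=\frac{Q_\mu}{d(\kappa)}\,\|w\|^2\|v\|^2\qquad(w\in V_\kappa[\mu],\ v\in V_\kappa).
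\end{equation}

A $U_t$-algebra is a C*-algebra $B$ with a continuous right coaction $\alpha:B\to B\otimes C(U_t)$. These are the objects of the Kasparov category $\KK^{U_t}$ \cite{BS}. Let $\cP_t$ be the localizing subcategory generated by the trivial actions, and let $\cN_t$ be the full subcategory of those $B$ for which $B\rtimes U_t\simeq0$ in $\KK$. We use the following facts.

\begin{enumerate}[label=(K\arabic*),leftmargin=1.1cm]
\item The category $\KK^{U_t}$ is triangulated and has countable direct sums, so its idempotents split. Equivariantly semisplit extensions give exact triangles. Homotopy invariant, stable and split exact functors on $U_t$-algebras extend uniquely to $\KK^{U_t}$, and so do natural transformations between them \cite[\S4]{NV}.
\item If the action on $A$ is trivial, then $\KK^{U_t}(A,B)\cong\KK(A,B\rtimes U_t)$ naturally \cite{Ve}. Hence $\KK^{U_t}(\cP_t,\cN_t)=0$, and every $B$ lies in an exact triangle $B'\to B\to B''\to B'[1]$ with $B'\in\cP_t$ and $B''\in\cN_t$ \cite[\S3]{Me}.
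\item The restriction functor $\Res:\KK^{U_t}\to\KK^T$ has the right adjoint $\Ind A=(A\otimes C(U_t))^T$. The unit is the coaction, and the counit is induced by the counit of $C(U_t)$ \cite[Proposition 4.7]{NV}. Both functors are exact and preserve direct sums.
\item The category $\KK^U$ is generated by the trivial actions \cite{MN2}, and so is $\KK^{\mathrm{SU}_q(2)}$ \cite{Vo1}. If $S$ is a torus and $H$ is a compact Lie group, $\KK^{H\times S}$ is generated by the algebras on which $S$ acts trivially; this follows from Takai duality and the Pimsner-Voiculescu triangle. In particular, a morphism of $\KK^S$ is invertible as soon as its crossed product is.
\end{enumerate}

\begin{convention}
Passing to opposite algebras and applying the unitary antipode exchanges right and left coactions. Every statement about $U_t$-algebras thus has a mirror version for left $U_t$-algebras, for which we keep the same notation.
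\end{convention}

\subsection{Cotensor products}
Let $(B,\alpha)$ be a $U_t$-algebra and $(E,\beta)$ a left $U_t$-algebra. Given an irreducible unitary corepresentation $u=(u_{ij})$, a $u$-multiplet is a family $(b_j)$ in $B$ or in its multiplier algebra with $\alpha(b_j)=\sum_ib_i\otimes u_{ij}$, or a family $(x_j)$ in $E$ with $\beta(x_i)=\sum_ju_{ij}\otimes x_j$. The cotensor product $B\bx E$ is the closed span in $B\otimes E$ of the elements $\sum_jb_j\otimes x_j$, where $(b_j)$ in $B$ and $(x_j)$ in $E$ are multiplets for the same $u$. It is a C*-algebra, being the closure of the algebraic cotensor product.

\begin{definition}
We call $B$ free if, for each $u$, there is a finite matrix $v=(v_{kj})$ of multipliers of $B$ whose rows are $u$-multiplets and such that $v^*v=1$.
\end{definition}

For example, $C(U_t)$ is free, with $v=u$. Let $\mathcal H$ be the sum of infinitely many copies of each $V_\lambda$. The stabilization $B_s=\mathfrak K(\mathcal H\otimes B)$ of any $B$ is free, because $V\otimes\mathcal H\cong\mathcal H$ for every nonzero $V$. It is equivariantly Morita equivalent to $B$. Its fixed point algebras $B_s^{U_t}$ and $B_s^T$ are Morita equivalent to $B\rtimes U_t$ and $B\rtimes T$.

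\begin{lemma}\label{cotensor}
If $B$ is free, then $E\mapsto B\bx E$ extends to an additive functor from the Kasparov category of left $U_t$-algebras to $\KK$.
\end{lemma}

\begin{proof}
The functor is homotopy invariant. It is split exact, since an equivariant splitting decomposes the algebraic cotensor product by bounded projections. For stability, it suffices to show that if $p$ is a full invariant projection in the multiplier algebra of $E$, then $1\otimes p$ is full for $B\bx E$.

Let $(x_j)$ and $(x'_j)$ be $u$-multiplets in $E$ and let $b,b'\in B^{U_t}$. The elements $y_k=\sum_jv_{kj}b\otimes x_j$ and $y_k'=\sum_jv_{kj}b'\otimes x_j'$ lie in $B\bx E$, and
$$\sum_ky_k^*(1\otimes p)y_k'=b^*b'\otimes\sum_jx_j^*px_j'.$$
By the orthogonality relations, the sums $\sum_jx_j^*px_j'$ span a dense subspace of the image of $\overline{EpE}=E$ under the conditional expectation onto $E^{U_t}$. The ideal generated by $1\otimes p$ therefore contains $B^{U_t}\otimes E^{U_t}$, which contains an approximate unit of $B\otimes E$. We conclude by (K1).
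\end{proof}

Cotensor products over $T$ are written $A\bx_TE$; they are the fixed point algebras of the antidiagonal action. In particular $\Ind A=A\bx_TC(U_t)$. Free actions of $U_t$ restrict to free actions of $T$. When $T$ acts freely on one factor, $A\bx_TE$ is naturally Morita equivalent to $(A\otimes E)\rtimes T$. It is then functorial in both variables for equivariant KK-theory, also in the presence of further commuting actions of compact groups.

\subsection{Descent}
Let $F:\mathcal A\to\mathcal B$ be an additive functor with right adjoint $J$, unit $\eta$ and counit $\epsilon$. The composite $\sC=FJ$ is a comonad, with comultiplication $\delta=F\eta J$. A comodule is an object $A$ of $\mathcal B$ with a morphism $a:A\to\sC A$ such that $\epsilon_Aa=\id$ and $\sC(a)a=\delta_Aa$. The next lemma is standard, compare \cite{Ba}; we include the short proof.

\begin{lemma}\label{descent}
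Assume that idempotents split in $\mathcal A$ and that $\eta$ has a natural left inverse $r$. Then $B\mapsto(FB,F\eta_B)$ is an equivalence from $\mathcal A$ to the category of $\sC$-comodules. Moreover, for every $B$, the diagram
$$B\longrightarrow JFB\rightrightarrows JFJFB$$
with arrows $\eta_B$, $JF\eta_B$ and $\eta_{JFB}$ is a split equalizer.
\end{lemma}

\begin{proof}
The diagram is split by $r_B$ and $r_{JFB}$. Any $g:B\to B'$ equals $r_{B'}JF(g)\eta_B$, so $F$ is faithful. If $f:FB\to FB'$ is a morphism of comodules, then $F$ maps $r_{B'}J(f)\eta_B$ to $f$. Thus the functor is fully faithful.

Let $(A,a)$ be a comodule and put $e=r_{JA}J(a):JA\to JA$. Then $F(e)a=F(r_{JA})\delta_Aa=a$. Using twice the naturality of $r$, we get
$$J(a)e=r_{J\sC A}\,J(\sC(a)a)=r_{J\sC A}\,J(\delta_Aa)=\eta_{JA}\,e.$$
Applying $F$ and composing with $\epsilon_{\sC A}$ gives $a\,\epsilon_AF(e)=F(e)$. Hence $F(e)$ is an idempotent whose image is the subcomodule $a:A\to\sC A$. By faithfulness $e$ is an idempotent, and its image is sent to $(A,a)$.
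\end{proof}

\section{The quantum flag manifold}

For $\mu\in P$, let $\cL_\mu$ be the closed span in $C(U_t)$ of the $c_{w,v}$ with $w$ of weight $\mu$, and let $L^2_\mu$ be its closure in $L^2(U_t)$. The algebra $C(X_t)=\cL_0=\Ind\C$ is the quantum flag manifold. The line bundle $\cL_\mu$ defines a class $\ell_\mu\in\KK^{U_t}(\C,C(X_t))$, adjoint to $e^\mu\in\KK^T(\C,\C)$. The purpose of this section is to prove that
$$\phi=(\ell_{\nu_1},\dots,\ell_{\nu_N}):\C^N\longrightarrow C(X_t)$$
is invertible in $\KK^{U_t}$, and to draw the consequences. In the first two subsections we work with $t=q>1$.

\subsection{Toeplitz operators}
For $\lambda\in P^+$, the space $H_\lambda=\{c_{\eta_\lambda,v}:v\in V_\lambda\}\subset L^2_\lambda$ is a subrepresentation isomorphic to $V_\lambda$. We set $H_\lambda=0$ for $\lambda\notin P^+$, and we denote by $p_\lambda$ the projection of $L^2_\lambda$ onto $H_\lambda$. Below, $\lambda=\mu+n\rho$ with $\mu$ fixed and $n\to+\infty$. For fixed $\nu$, the ratio $d(\lambda+\nu)/d(\lambda)$ then stays bounded away from $0$ and $\infty$. The projection onto the $V_\kappa$-isotypic component of a representation is denoted by $\Pi_\kappa$.

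\begin{lemma}\label{CG}
Let $V$ be a finite-dimensional representation and $\nu\in P$. There is a constant $C$ such that, for all $w\in V[\nu]$,
\begin{enumerate}[label=(\roman*)]
\item $\|(1-\Pi_{\lambda+\nu})(w\otimes\eta_\lambda)\|\to0$,
\item $\|w\|\leq C\,\|\Pi_{\lambda+\nu}(\eta_\lambda\otimes w)\|$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V=V_\omega$. One of the two standard braidings $\sigma:V\otimes V_\lambda\to V_\lambda\otimes V$ satisfies
$$\sigma(w\otimes\eta_\lambda)=q^{(\lambda,\nu)}\,\eta_\lambda\otimes w.$$
The operator $\sigma^*\sigma$ is the double braiding. So on the $V_\kappa$-isotypic component, $\sigma$ is a unitary multiplied by $q^{(c(\kappa)-c(\lambda)-c(\omega))/2}$, where $c(\kappa)=(\kappa,\kappa+2\rho)$. If $\kappa=\lambda+\nu'$ with $\nu'$ a weight of $V$, this exponent differs from $(\lambda,\nu')$ by a constant independent of $\lambda$. Hence, up to a positive factor independent of $\lambda$ and $w$,
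$$\|\Pi_{\lambda+\nu'}(w\otimes\eta_\lambda)\|=q^{-(\lambda,\nu'-\nu)}\,\|\Pi_{\lambda+\nu'}(\eta_\lambda\otimes w)\|.$$
Since $w\otimes\eta_\lambda$ has weight $\lambda+\nu$, only the weights $\nu'\geq\nu$ contribute. For $\nu'>\nu$ we have $(\lambda,\nu'-\nu)\to+\infty$, which proves (i). The case $\nu'=\nu$ then gives (ii).
\end{proof}

\begin{lemma}\label{toeplitz}
Let $c\in\cL_\nu$ act by left multiplication from $L^2_\lambda$ to $L^2_{\lambda+\nu}$. Then $\|p_{\lambda+\nu}\,c-c\,p_\lambda\|\to0$.
\end{lemma}

\begin{proof}
By density we may take $c=c_{w,v}$. For $z\in V_\lambda$ we have
$$c\,c_{\eta_\lambda,z}=\sum_{\nu'\geq\nu}c_{\,\Pi_{\lambda+\nu'}(w\otimes\eta_\lambda),\,v\otimes z}.$$
The term $\nu'=\nu$ lies in $H_{\lambda+\nu}$, because $\Pi_{\lambda+\nu}(w\otimes\eta_\lambda)$ is a highest weight vector or zero. By \eqref{schur} and Lemma \ref{CG}(i), the other terms have norm $o(1)\|c_{\eta_\lambda,z}\|_2$, uniformly in $z$. Thus $\|(1-p_{\lambda+\nu})cp_\lambda\|\to0$. The same statement for $c^*\in\cL_{-\nu}$ gives $\|p_{\lambda+\nu}c(1-p_\lambda)\|\to0$.
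\end{proof}

Consider the Hilbert $c_0(\Z)$-module whose fiber at $n$ is $L^2_{\mu+n\rho}$, with the left action of $C(X_q)$. By Lemma \ref{toeplitz}, the invariant projection $(p_{\mu+n\rho})_n$ commutes with $C(X_q)$ modulo compact operators. It defines a class
$$\partial_\mu\in\KK_1^{U_q}(C(X_q),c_0(\Z)),$$
where $U_q$ acts trivially on $c_0(\Z)$. The ring $R(U)=\KK^{U_q}(\C,\C)$ acts on this group through the second variable.

\begin{lemma}\label{linear}
The additive map sending $e^\mu\in R(T)$ to $\partial_\mu$ is $R(U)$-linear.
\end{lemma}

\begin{proof}
Let $V$ be a representation with an orthonormal basis $(e_i)$ of vectors of weights $\mu_i$. The class $[V]\partial_\mu$ is given by the spaces $L^2_\lambda\otimes V$ and the projections $p=p_\lambda\otimes1$. The class $\sum_i\partial_{\mu+\mu_i}$ is given by the spaces $\bigoplus_iL^2_{\lambda+\mu_i}$ and the projections $p'=\bigoplus_ip_{\lambda+\mu_i}$. Consider
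$$R:L^2_\lambda\otimes V\to\bigoplus_iL^2_{\lambda+\mu_i},\qquad x\otimes v\mapsto(x\,c_{e_i,v})_i.$$
This map is equivariant and commutes with $C(X_q)$. It is bounded uniformly in $\lambda$, since right multiplication by an element of $\mathcal O(U_q)$ is bounded on $L^2(U_q)$. By Lemma \ref{toeplitz}, the operator $Y=p'Rp$ intertwines $pfp$ and $p'fp'$ up to $o(1)$, for every $f\in C(X_q)$.

Identify $H_\lambda\otimes V$ with $V_\lambda\otimes V$. The $i$-th component of $Yz$ is $c_{y_i,z}$, where $y_i=\Pi_{\lambda+\mu_i}(\eta_\lambda\otimes e_i)$. For large $n$, the space $S_\nu$ of highest weight vectors of weight $\lambda+\nu$ in $V_\lambda\otimes V$ has the same dimension as $V[\nu]$. So by Lemma \ref{CG}(ii), the map
$$V[\nu]\to S_\nu,\qquad w\mapsto\Pi_{\lambda+\nu}(\eta_\lambda\otimes w)$$
is bijective, with uniformly bounded inverse. On the isotypic component $S_\nu\otimes V_{\lambda+\nu}$, the operator $Y$ is the adjoint of this map tensored with the identity, multiplied by the factor $(Q_\nu d(\lambda)/d(\lambda+\nu))^{1/2}$ coming from \eqref{schur}. Hence, for large $n$, $Y$ is a bijection between the ranges of $p$ and $p'$ with uniformly bounded inverse.

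As $Y^*Y$ commutes asymptotically with every $pfp$, the equivariant unitaries $Y|Y|^{-1}$ still intertwine the compressions up to $o(1)$. Only finitely many other values of $n$ give nonzero ranges, and these ranges are finite-dimensional. The two projections are therefore equivalent modulo compact operators, through an invariant partial isometry commuting with $C(X_q)$ modulo compact operators. So they define the same class.
\end{proof}

\subsection{Equivariant K-homology classes}

\begin{proposition}\label{index}
There are classes $D_n\in\KK^{U_q}(C(X_q),\C)$, for $n\geq0$, such that for each $\nu\in P$ we have $D_n\ell_\nu=[V_{n\rho+\nu}]$ for all large $n$.
\end{proposition}

\begin{proof}
We first show that $\partial_0=0$. Let $s$ be the shift automorphism of $c_0(\Z)$, so that $s\partial_\mu=\partial_{\mu+\rho}$. The polynomial
$$\chi(s)=\prod_{w\in W}(s-e^{w\rho})\in R(U)[s]$$
vanishes at $s=e^\rho$. By Lemma \ref{linear}, we get $\chi(s)\partial_0=0$. Now $c_0(\Z)$ is a direct sum of copies of $\C$, so its endomorphism ring in $\KK^{U_q}$ is the ring of $R(U)$-linear endomorphisms of $R(U)[s^{\pm1}]$. As $\chi$ is monic with constant term $\pm1$, the quotient $R(U)[s^{\pm1}]/(\chi)$ is free over $R(U)$. Multiplication by $\chi(s)$ thus has a left inverse, and $\partial_0=0$.

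For $\nu\in P$, let $\cT_\nu$ be the space of pairs $(c,(y_n)_{n\geq0})$, where $c\in\cL_\nu$, $y_n\in\mathfrak B(H_{n\rho},H_{n\rho+\nu})$ and
$$\|y_n-p_{n\rho+\nu}\,c\,p_{n\rho}\|\to0.$$
By Lemma \ref{toeplitz}, $\cT_0$ is a $U_q$-algebra and $\cT_\nu$ is an equivariant Hilbert $\cT_0$-module. We have an equivariantly semisplit extension
$$0\longrightarrow\mathcal J=\bigoplus_{n\geq0}\mathfrak B(H_{n\rho})\longrightarrow\cT_0\longrightarrow C(X_q)\longrightarrow0.$$
The ideal $\mathcal J$ is equivariantly Morita equivalent to the direct summand $c_0(\Z_{\geq0})$ of $c_0(\Z)$, and under this identification the class of the extension is $\partial_0$. So the quotient map has a right inverse $\varsigma\in\KK^{U_q}(C(X_q),\cT_0)$. We define $D_n$ as the composite of $\varsigma$, the evaluation at $n$, and the Morita equivalence $H_{n\rho}$.

There are finitely many $c_i\in\cL_\nu$ with $\sum_ic_ic_i^*=1$. By Lemma \ref{toeplitz}, the identity of $\cT_\nu$ is therefore a compact operator. So $\cT_\nu$ defines a class in $\KK^{U_q}(\C,\cT_0)$, which lifts $\ell_\nu$ and whose evaluation at $n$ is $[H_{n\rho+\nu}]$. It differs from the lift $\varsigma\ell_\nu$ by an element of $\KK^{U_q}(\C,\mathcal J)=\bigoplus_nR(U)$. Such an element has only finitely many nonzero components, and the proposition follows.
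\end{proof}

\begin{theorem}\label{flag}
For every $t>0$ and every basis of $R(T)$ over $R(U)$ made of characters, the class $\phi:\C^N\to C(X_t)$ is invertible in $\KK^{U_t}$.
\end{theorem}

\begin{proof}
For $t=1$ this is classical \cite{McL,MN2}. Since $U_t\cong U_{1/t}$, we may assume that $t=q>1$. For large $n$, Proposition \ref{index} gives
$$D_n\Ind(e^{\nu_k})\,\ell_{\nu_j}=\mathrm{ch}(e^{n\rho+\nu_k}e^{\nu_j})\qquad(1\leq j,k\leq N).$$
This matrix is invertible over $R(U)$, by unimodularity. Hence $\phi$ has a left inverse, and $C(X_q)\simeq\C^N\oplus Z$ for some $Z$.

The algebra $C(X_q)$ has a composition series with $N$ subquotients, each of which is an algebra of compact operators \cite{SD,NT1}. The connected group $T$ preserves its ideals and acts on the subquotients through unitary representations. The extensions are equivariantly semisplit by nuclearity, and $\KK_1^T(\C,\C)=0$. It follows that $C(X_q)\simeq\C^N$ in $\KK^T$. Thus $\Res\phi$ is a left invertible square matrix over the commutative ring $R(T)$, so it is invertible and $\Res Z\simeq0$. By (K3) we have $\KK^{U_q}(Z,C(X_q))=\KK^T(Z,\C)=0$. As $Z$ is a direct summand of $C(X_q)$, it vanishes.
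\end{proof}

\subsection{Restriction to the torus}
If $B$ is a free $U_t$-algebra, its weight space $B_\nu$ for the action of $T$ is a Hilbert $B^T$-module on which $B^{U_t}$ acts by compact operators.

\begin{corollary}\label{weights}
If $B$ is free, the modules $B_{\nu_1},\dots,B_{\nu_N}$ define a KK-equivalence $(B^{U_t})^N\to B^T$.
\end{corollary}

\begin{proof}
We have $B\bx\C=B^{U_t}$. The coaction identifies $B^T$ with $B\bx C(U_t/T)$, and $B_\nu$ with the cotensor product of $B$ and the corresponding line bundle over $U_t/T$. Apply the functor of Lemma \ref{cotensor} to the mirror version of Theorem \ref{flag}.
\end{proof}

For any $U_t$-algebra $B$, let $\Phi_B:B^N\to\Ind\Res B$ be the morphism whose $j$-th component is adjoint to multiplication by $e^{\nu_j}$ on $\Res B$. It is natural in $B\in\KK^{U_t}$ and compatible with suspension. Since $\nu_1=0$, its first component is the unit of the adjunction.

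\begin{proposition}\label{split}
The following statements hold for every $t>0$.
\begin{enumerate}[label=(\roman*)]
\item The functor $\Ind$ takes values in $\cP_t$, and $\Phi_B$ is invertible for all $B\in\cP_t$.
\item If $B\in\cN_t$, then $\Res B\simeq0$.
\item The category $\KK^{U_t}$ is the product of $\cP_t$ and $\cN_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the action on $A$ is trivial, then $\Ind A=A\otimes C(X_t)$ and $\Phi_A=\id_A\otimes\phi$. By Theorem \ref{flag}, $\Phi_A$ is invertible and $\Ind A\in\cP_t$. The trivial actions generate both $\cP_t$ and $\KK^T$, whence (i). Corollary \ref{weights}, applied to $B_s$, gives $B\rtimes T\simeq(B\rtimes U_t)^N$. Together with (K4), this proves (ii).

By (i), every object of $\cP_t$ is a direct summand of an induced algebra. So $\KK^{U_t}(\cN_t,\cP_t)=0$ by (ii) and (K3). The triangles of (K2) therefore split, and there are no nonzero morphisms between the two subcategories in either direction.
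\end{proof}

\begin{remark}
Through Baaj-Skandalis duality, (ii) implies the Baum-Connes property with coefficients for the dual of $U_q$, in the formulation of \cite{Me}. For us it is a step towards the comparison between different values of $t$, to which we now turn.
\end{remark}

\section{The classical limit functor}

Let $I$ be the closed interval with endpoints $1$ and $q$. We identify the Hilbert spaces $V_\lambda$ for the various $t\in I$ as in \cite{NT1}, so that the action of $T$ is constant and the generators act continuously in $t$. The algebras $C(U_t)$ then form a nuclear continuous field $\Gamma$ over $I$. The coproducts and counits assemble into $C(I)$-linear morphisms $\Gamma\to\Gamma\otimes_I\Gamma$ and $\Gamma\to C(I)$, where $\otimes_I$ is the fiberwise tensor product. The torus acts freely on $\Gamma$ by left translations and by right translations.

\subsection{KK-constant fields}

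\begin{definition}
Let $S$ be a torus, possibly trivial. An $S$-field is a nuclear continuous $C(I)$-algebra with a $C(I)$-linear action of $S$. It is KK-constant if all the evaluations $\ev_t$ are invertible in $\KK^S$.
\end{definition}

By (K4), an $S$-field is KK-constant exactly when its crossed product by $S$ is. Dadarlat \cite{Da} proved that a $C(I)$-linear KK-class between nuclear continuous $C(I)$-algebras is invertible if all its fibers are. Applying this to crossed products, we obtain the following.

\begin{lemma}\label{fiberwise}
Let $\mathbf A$ and $\bB$ be $S$-fields, and assume that there is an $S$-equivariant $C(I)$-linear KK-class from $\mathbf A$ to $\bB$ whose fibers are invertible. If $\mathbf A$ is KK-constant, then so is $\bB$.
\end{lemma}

If $\bB$ is an $S\times T$-field, we write $\bB\bx_I\Gamma$ for the field with fibers $B_t\bx_TC(U_t)$, that is, $(\bB\otimes_I\Gamma)^T$. It is again an $S\times T$-field, with $T$ acting by right translations.

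\begin{lemma}\label{induced}
If $\bB$ is KK-constant, then so is $\bB\bx_I\Gamma$.
\end{lemma}

\begin{proof}
Let $\mathbf X\subset\Gamma$ be the subfield with fibers $C(U_t/T)$. Both translation actions on $\Gamma$ are free, so we have $C(I)$-linear Morita equivalences
$$(\bB\bx_I\Gamma)\rtimes(S\times T)\sim(\bB\otimes_I\Gamma)\rtimes(S\times T\times T)\sim(\bB\otimes_I\mathbf X)\rtimes(S\times T).$$
The weight spaces of $\Gamma$ of weights $\nu_1,\dots,\nu_N$ for the right translations define a $T$-equivariant $C(I)$-linear class from $C(I)^N$ to $\mathbf X$. Its fibers are invertible, by the mirror version of Theorem \ref{flag}. Tensoring with $\bB$ and using Lemma \ref{fiberwise}, we see that $\bB\otimes_I\mathbf X$ is KK-constant. The lemma follows.
\end{proof}

Taking $S=T$ and $\bB=C(I)\otimes C(T)$, we find that $\Gamma$ is a KK-constant $T\times T$-field, as was shown by Yamashita \cite{Ya}. We put
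$$\theta=\ev_1\,\ev_q^{-1}\in\KK^{T\times T}(C(U_q),C(U)).$$
The point is that $\theta$ respects the coproducts, and more generally the coactions of any KK-constant field.

\begin{lemma}\label{transport}
Let $\bB$ be a KK-constant $S\times T$-field, and let $\boldsymbol\alpha:\bB\to\bB\bx_I\Gamma$ be an equivariant $C(I)$-linear $*$-homomorphism with fibers $\alpha_t$. Put $\theta_\bB=\ev_1\ev_q^{-1}:B_q\to B_1$. Then
$$(\theta_\bB\bx_T\theta)\,\alpha_q=\alpha_1\,\theta_\bB\qquad\text{in }\KK^{S\times T}.$$
\end{lemma}

\begin{proof}
The algebra $\bB\bx_T\Gamma$ is a field over $I\times I$. Let $m:\bB\bx_T\Gamma\to\bB\bx_I\Gamma$ be the restriction to the diagonal. We have $\ev_t\,m=\ev_t\bx_T\ev_t$. The right-hand side is invertible, and so is $\ev_t$ on the left-hand side, by Lemma \ref{induced}. Hence $m$ is invertible, and
$$(\ev_t\bx_T\ev_t)\,m^{-1}\boldsymbol\alpha=\alpha_t\,\ev_t\qquad(t\in I).$$
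It remains to compare the cases $t=q$ and $t=1$.
\end{proof}

\subsection{Construction of the functor}
For $t>0$, let $\sC_t=\Res\Ind$ be the comonad on $\KK^T$ given by (K3). We have $\sC_tA=A\bx_TC(U_t)$, and the structure maps are induced by the coproduct and the counit of $C(U_t)$. Every $U_t$-algebra $(B,\alpha)$ defines a $\sC_t$-comodule $(\Res B,\alpha)$, which we call its descent datum.

\begin{proposition}\label{comonad}
The class $\theta$ induces an isomorphism of comonads $\sC_q\to\sC_1$.
\end{proposition}

\begin{proof}
The evaluations give natural isomorphisms $A\bx_T\Gamma\to\sC_tA$, and we consider $\id\bx_T\theta$. It respects the comultiplications, by Lemma \ref{transport} applied to the coproduct of $\Gamma$. The counit of $\Gamma$ gives a natural map $A\bx_T\Gamma\to A\otimes C(I)$, whose evaluations at $q$ and at $1$ are homotopic. So the counits are respected too.
\end{proof}

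\begin{theorem}\label{main}
For every $U_q$-algebra $(B,\alpha)$ there are a $U$-algebra $(\Cl(B),\alpha')$ and an isomorphism $\kappa:\Res B\to\Res\Cl(B)$ in $\KK^T$ such that
\begin{equation}\label{datum}
(\kappa\bx_T\theta)\,\alpha=\alpha'\kappa.
\end{equation}
The pair $(\Cl(B),\kappa)$ is unique up to a unique isomorphism in $\KK^U$. It defines an exact functor $\Cl:\KK^{U_q}\to\KK^U$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item It vanishes on $\cN_q$ and restricts to an equivalence of triangulated categories $\cP_q\to\KK^U$. Consequently,
$$\KK^{U_q}\simeq\KK^U\times\cN_q.$$
\item It commutes with induction from $T$, and it sends the trivial action on a C*-algebra to the trivial action on the same algebra.
\item There is a natural KK-equivalence $\Cl(B)\rtimes U\simeq B\rtimes U_q$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{split}(i), the adjunction (K3) restricts to one between $\cP_t$ and $\KK^T$, and its unit has a natural left inverse, namely the first component of $\Phi^{-1}$. By Lemma \ref{descent}, taking descent data is an equivalence from $\cP_t$ to the category of $\sC_t$-comodules. For $t=1$ we have $\cP_1=\KK^U$ by (K4).

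Proposition \ref{comonad} identifies the comodules over $\sC_q$ and over $\sC_1$. Condition \eqref{datum} says that $\kappa$ is an isomorphism between the descent data of $B$ and $\Cl(B)$. This proves existence, uniqueness and functoriality, and shows that $\Cl$ is an equivalence on $\cP_q$. It vanishes on $\cN_q$ by Proposition \ref{split}(ii).

All the functors and transformations involved commute with suspension. Let $\Xi$ be the image under $\Cl$ of an exact triangle. Then $\Res\Xi$ is exact, by naturality of $\kappa$, and so is $\Ind\Res\Xi$. Through $\Phi$, the latter is the sum of $N$ copies of $\Xi$. Direct summands of exact triangles are exact \cite[Proposition 1.2.3]{Ne}, so $\Cl$ is exact. With Proposition \ref{split}(iii), this proves (i).

The descent datum of $\Ind A$ is the cofree comodule $\sC_tA$, and isomorphisms of comonads preserve cofree comodules. The descent datum of a trivial action is the map $a\mapsto a\otimes1$, which lifts to $A\bx_T\Gamma$ and is thus preserved by $\theta$. This proves (ii).

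Finally, let $A$ carry the trivial action. By (K2), (i) and (ii), we have natural isomorphisms
$$\KK(A,B\rtimes U_q)\cong\KK^{U_q}(A,B)\cong\KK^U(A,\Cl(B))\cong\KK(A,\Cl(B)\rtimes U).$$
Assertion (iii) follows from the Yoneda lemma.
\end{proof}

\begin{corollary}
The categories $\KK^{\mathrm{SU}_q(2)}$ and $\KK^{\mathrm{SU}(2)}$ are equivalent. More generally, if a compact quantum group is monoidally equivalent to $U_q$, then its Kasparov category is equivalent to $\KK^U\times\cN_q$.
\end{corollary}

\begin{proof}
For $\mathrm{SU}(2)$ we have $\cN_q=0$ by (K4). Monoidally equivalent compact quantum groups have equivalent Kasparov categories \cite[Theorem 8.5]{Vo1}.
\end{proof}

\subsection{Quantization of arbitrary actions}
The inverse of the equivalence $\cP_q\to\KK^U$ quantizes every action of $U$. We now realize it at the level of C*-algebras. The algebra $\cQ$ below takes the place of the bi-Galois object that the Drinfeld twist would define if it were a cocycle.

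\begin{theorem}\label{quant}
There is a C*-algebra $\cQ$ with commuting actions of $U$ and $U_q$ such that, for every $U$-algebra $A$, the $U_q$-algebra
$$A_q=(A\otimes\cQ)\rtimes U$$
belongs to $\cP_q$ and satisfies $\Cl(A_q)\simeq A$, naturally in $A\in\KK^U$. In particular, $A_q\simeq A$ in $\KK^T$, we have $A_q\rtimes U_q\simeq A\rtimes U$, and
$$\KK^{U_q}(A_q,A'_q)\cong\KK^U(A,A')$$
for all $U$-algebras $A$ and $A'$.
\end{theorem}

\begin{proof}
Let $H$ be a second copy of $U$. Denote by $\cP^H_q\subset\KK^{H\times U_q}$ the localizing subcategory generated by the algebras on which $U_q$ acts trivially. The adjunction (K3) holds for the subgroup $H\times T$ of $H\times U_q$, and the tensor product of $\phi$ with any $H$-algebra is invertible. In view of (K4), the proof of Proposition \ref{split}(i) applies unchanged. So Lemma \ref{descent} identifies $\cP^H_q$ with the category of $\sC_q$-comodules in $\KK^{H\times T}$. As before, $\theta$ identifies these with the $\sC_1$-comodules.

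Let $H$ act on $C(U)$ by left translations and $U$ by right translations. We define $\cQ\in\cP^H_q$ as the object whose descent datum corresponds to that of $C(U)$.

Regard $A$ as an $H$-algebra and consider the functor $F_A=(A\otimes-)\rtimes H$. It commutes with restriction to $T$, with induction and with cotensor products by $\Gamma$. It is exact and preserves direct sums, so it maps $\cP^H_q$ into $\cP_q$. Hence $A_q=F_A(\cQ)$ lies in $\cP_q$, and its descent datum corresponds under $\theta$ to that of $F_A(C(U))$. This correspondence is natural in $A$, because exterior Kasparov products commute. Since $F_A(C(U))$ is naturally and $U$-equivariantly Morita equivalent to $A$, we get $\Cl(A_q)\simeq A$. The remaining assertions follow from Theorem \ref{main}.
\end{proof}

\section{The Mackey analogy with coefficients}

In this section we compute the classical limit of actions that come in continuous families, and we apply the result to the quantized real forms.

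\subsection{Continuous fields of actions}
By a field of actions we mean a nuclear continuous $C(I)$-algebra $\bB$ with a $C(I)$-linear morphism $\bB\to\bB\otimes_I\Gamma$ that makes each fiber $B_t$ a $U_t$-algebra. It is a $T$-field by restriction. The stabilizations of the fibers form a field of actions $\bB_s=\mathfrak K(\mathcal H)\otimes\bB$. Averaging against the Haar states is a $C(I)$-linear conditional expectation on $\bB_s$. Its range $\bB_s^{\mathbf U}$ is a nuclear continuous field, whose fiber at $t$ is Morita equivalent to $B_t\rtimes U_t$.

\begin{theorem}\label{fields}
Let $\bB$ be a field of actions such that $\bB_s^{\mathbf U}$ is KK-constant. Then $\bB$ is a KK-constant $T$-field, and $\Cl(B_q)\simeq B_1$ in $\KK^U$.
\end{theorem}

\begin{proof}
The weight spaces of $\bB_s$ of weights $\nu_1,\dots,\nu_N$ define a $C(I)$-linear class from $(\bB_s^{\mathbf U})^N$ to $\bB_s^T$. Its fibers are invertible by Corollary \ref{weights}. By Lemma \ref{fiberwise}, the field $\bB_s^T$ is KK-constant. It is Morita equivalent to $\bB\rtimes T$, so $\bB$ is a KK-constant $T$-field. Lemma \ref{transport} now shows that $\kappa=\theta_\bB$ satisfies \eqref{datum}.
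\end{proof}

The hypothesis is automatic for ergodic actions. Our identifications make the algebras $\mathcal O(U_t)$ into one coalgebra. A continuous family of ergodic actions consists of a comodule $\mathcal B$ over this coalgebra, with finite multiplicities and one-dimensional space of invariants, and of unital $\mathcal O(U_t)$-comodule $*$-algebra structures on $\mathcal B$ depending continuously on $t\in I$. We require the normalized invariant functional to be positive and faithful for each $t$. By coamenability, the universal and reduced completions coincide \cite{Li} and give a nuclear C*-algebra $B_t$ \cite{DLRZ}. The universal norm is upper semicontinuous in $t$ and the reduced norm is lower semicontinuous, so the $B_t$ form a field of actions $\bB$.

\begin{corollary}\label{ergodic}
For every continuous family of ergodic actions, $\Cl(B_q)\simeq B_1$.
\end{corollary}

\begin{proof}
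Let $V$ be a finite sum of the spaces $V_\lambda$. The fixed point algebras $(\End(V)\otimes B_t)^{U_t}$ form a continuous field of finite-dimensional C*-algebras. Their dimension depends only on the multiplicities of $\mathcal B$ and on the fusion rules, so it is constant. This field is therefore locally trivial, hence trivial over $I$. The algebra $\bB_s^{\mathbf U}$ is the inductive limit of these fields. It follows that its evaluations induce isomorphisms in K-theory between algebras of the bootstrap class, so they are KK-equivalences.
\end{proof}

\subsection{Classical limits of cotensor products}
Let $(E,\beta)$ be a free left $U_q$-algebra. By the mirror version of Lemma \ref{cotensor}, $B\mapsto B\bx E$ is an additive functor from $\KK^{U_q}$ to $\KK$. The mirror version of Theorem \ref{main} provides a classical limit $\Cl(E)$, characterized by means of the same class $\theta$.

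\begin{proposition}\label{pairing}
There is a split monomorphism in $\KK$, natural in $B\in\KK^{U_q}$,
$$(\Cl(B)\otimes\Cl(E))\rtimes U\longrightarrow B\bx E.$$
It is invertible when $B\in\cP_q$.
\end{proposition}

\begin{proof}
We have a natural decomposition $B\simeq B'\oplus B''$ with $B'\in\cP_q$ and $B''\in\cN_q$, and $\Cl(B)\simeq\Cl(B')$. So it suffices to construct a natural isomorphism for $B\in\cP_q$.

For every $T$-algebra $A$, the map $\id\otimes\beta$ identifies $A\bx_TE$ with $(\Ind A)\bx E$. Split equalizers are preserved by all functors. Applying $-\bx E$ to the one in Lemma \ref{descent}, we find that $B\bx E$ is the equalizer in $\KK$ of the two morphisms
\begin{equation}\label{fork}
\alpha\bx_T\id,\ \id\bx_T\beta:\quad B\bx_TE\rightrightarrows B\bx_TC(U_q)\bx_TE.
\end{equation}
After stabilization we may assume that $\Cl(E)$ is free. The same argument for $t=1$ presents $\Cl(B)\bx\Cl(E)$ as the equalizer of the analogous pair of morphisms. By \eqref{datum} and its mirror version, $\theta$ and the two isomorphisms $\kappa$ identify this pair with \eqref{fork}. The equalizers are thus naturally isomorphic. Finally, $\Cl(B)\bx\Cl(E)$ is the fixed point algebra of a free action of $U$, so it is naturally Morita equivalent to $(\Cl(B)\otimes\Cl(E))\rtimes U$.
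\end{proof}

\subsection{A Connes-Kasparov map for every real form}
Let $G$ be a real form of the complexification of $U$, in standard position, and let $K=G\cap U$. For $t\in I$, let $U_t(\mathfrak k)$ be Letzter's left coideal $*$-subalgebra, as in \cite{DC}. Denote by $e_t$ the projection onto its fixed vectors in each $V_\lambda$. The rank of $e_t$ on $V_\lambda$ is $\dim V_\lambda^K$ for all $t$ \cite{Le,DCM}. The range of $e_t$ is the common kernel of finitely many operators that depend continuously on $t$ and generate $\mathfrak k_\C$ at $t=1$. Hence $e_t$ is continuous in $t$ on each $V_\lambda$.

The quantum symmetric space $C(K_t\backslash U_t)$ is the closed span of the $c_{w,v}$ with $e_tw=w$. Choosing continuous frames of the spaces $e_tV_\lambda$, we see that these algebras form a continuous family of ergodic actions. Corollary \ref{ergodic} gives the following.

\begin{corollary}\label{symmetric}
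The classical limit of $C(K_q\backslash U_q)$ is $C(K\backslash U)$. In particular, these two C*-algebras are $\KK^T$-equivalent.
\end{corollary}

Let $C^*(K_t)$ be the direct sum of the algebras $\End(Y)$, where $Y$ ranges over the classes of simple $U_t(\mathfrak k)$-modules occurring in the $V_\lambda$. It contains $e_t$ and acts on $L^2(U_t)$ by $x\triangleright c_{w,v}=c_{w,xv}$. For a $U_t$-algebra $(B,\alpha)$, we define $B\rtimes K_t$ as the closed span of $\alpha(B)(1\otimes C^*(K_t))$ in $B\otimes\mathfrak B(L^2(U_t))$. For $t=1$ this is the usual crossed product.

For $B=C(K_q\backslash U_q)$, conjugation by the unitary implementing $\alpha$ turns these operators into $b\otimes1$ and $\Delta(x)$ on $L^2(K_q\backslash U_q)\otimes L^2(U_q)$. Up to multiplicities, this is the regular representation of the Drinfeld double coideal \cite{DCDT}. Thus
$$C^*_{q,r}(G)=C(K_q\backslash U_q)\rtimes K_q,\qquad C^*(G_0^\star)=C(K\backslash U)\rtimes K.$$

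\begin{theorem}\label{CK}
For every real form $G$ and every $U_q$-algebra $B$, there is a natural split monomorphism in $\KK$
$$\Cl(B)\rtimes K\longrightarrow B\rtimes K_q.$$
It has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is invertible for $B\in\cP_q$. In particular, $A_q\rtimes K_q\simeq A\rtimes K$ for every $U$-algebra $A$.
\item For $B=C(K_q\backslash U_q)$, it is a morphism $C^*(G_0^\star)\to C^*_{q,r}(G)$.
\item For $G=\mathrm{SL}(2,\mathbb R)$, it is invertible for every $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $E_t\subset\mathfrak B(L^2(U_t))$ be the closed span of $C(U_t)C^*(K_t)$. For an irreducible corepresentation $u$ on $V$ and $x\in C^*(K_t)$, we have
\begin{equation}\label{commutation}
u^*(1\otimes x)u=(\pi_V\otimes\id)\Delta(x)\in\End(V)\otimes C^*(K_t),
\end{equation}
by the coideal property. So $E_t$ is a C*-algebra. It carries a left coaction, given by the coproduct on $C(U_t)$ and trivial on $C^*(K_t)$, whose fixed point algebra is $C^*(K_t)$. It is free, since its multiplier algebra contains $C(U_t)$.

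If $(x_i)$ is a $u$-multiplet in $E_t$, the elements $y_j=\sum_iu_{ij}^*x_i$ are invariant and $x_i=\sum_ju_{ij}y_j$. For a $u$-multiplet $(b_i)$ in $B$, we get $\sum_ib_i\otimes x_i=\sum_j\alpha(b_j)(1\otimes y_j)$. Any family $(y_j)$ in $C^*(K_t)$ arises in this way. Therefore
$$B\rtimes K_t=B\bx E_t.$$

It remains to compute $\Cl(E_q)$. Take $x=e_t$ in \eqref{commutation}. The component of the right-hand side in $\End(V)\otimes\End(Y)$ is the projection onto the fixed vectors of $V\otimes Y$, which is nonzero when $Y$ occurs in the dual of $V$. So the ideal generated by $e_t$ contains every block $\End(Y)$, and $e_t$ is a full invariant projection of $E_t$.

For $c\in\mathcal O(U_t)$ we have $e_tce_t=(e_t\triangleright c)e_t$. Hence the corner $e_tE_te_t$ is densely spanned by the elements $ce_t$ with $e_t\triangleright c=c$, and such an element determines $c$. Their product and involution are given by
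$$(ce_t)(c'e_t)=cc'e_t,\qquad(ce_t)^*=(e_t\triangleright c^*)e_t.$$
These formulas are continuous in $t$. So the corners form a continuous family of ergodic left actions, with fiber $C(U/K)$ at $t=1$. By the mirror version of Corollary \ref{ergodic}, we obtain $\Cl(E_q)\simeq C(U/K)$.

By Green's imprimitivity theorem, $(\Cl(B)\otimes C(U/K))\rtimes U$ is naturally Morita equivalent to $\Cl(B)\rtimes K$. Proposition \ref{pairing} now provides the split monomorphism and, with Theorem \ref{quant}, proves (i). Assertion (ii) follows from Corollary \ref{symmetric}. For $\mathrm{SL}(2,\mathbb R)$ we have $U=\mathrm{SU}(2)$, so $\cP_q$ is the whole Kasparov category by (K4), and (iii) follows from (i).
\end{proof}

\begin{remark}
The cokernel of the map of Theorem \ref{CK} is $B''\rtimes K_q$, where $B''$ is the component of $B$ in $\cN_q$. We do not prove that it vanishes in higher rank; its vanishing for all $B$ would be a quantum counterpart of the Baum-Connes conjecture with coefficients for $G$. Our comparison also takes place in KK-theory, and it does not produce an embedding of C*-algebras or a bijection between spectra as in \cite{GE}.
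\end{remark}

\end{document}
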